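\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools,enumerate,float}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Sc}{\mathcal{S}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\mul}{mul}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\dist}{dist}

\title[Commutators and products of positive operators]{A linear relation approach to multiplicative commutators and products of positive operators}
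\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study factorizations of invertible operators on a separable infinite-dimensional complex Hilbert space. We prove that such an operator is a multiplicative commutator if, and only if, it is not of the form $\lambda I+K$ with $K$ compact and $|\lambda|\neq1$. This completes a classification begun by {\sc Brown} and {\sc Pearcy} in 1966. We further show that every invertible operator is a product of five positive operators, of four self-adjoint operators, and of five involutions. All three numbers are optimal. The proofs rest on a triangular factorization, which is presented by treating Schur complements as {\em linear relations}.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The determinant decides many factorization problems for complex matrices. A matrix is a multiplicative commutator $XYX^{-1}Y^{-1}$ exactly when its determinant is one. By a theorem of {\sc Ballantine} \cite{Bal70}, every matrix with positive determinant is a product of five positive definite matrices. Bounded operators have no determinant, and the corresponding problems are of a different nature, see \cite{Wu89} for a survey.

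We settle two such problems on a separable infinite-dimensional complex Hilbert space. The first goes back to {\sc Brown} and {\sc Pearcy}. After determining all additive commutators in \cite{BP65}, they asked in \cite{BP66} which invertible operators $T$ can be written as
\begin{equation}\label{eq:comm}
T=XYX^{-1}Y^{-1}.
\end{equation}
They showed that \eqref{eq:comm} is impossible if
\begin{equation}\label{eq:thin}
T=\lambda I+K,\qquad \lambda\in\C,\quad K\text{ compact},
\end{equation}
with $|\lambda|\neq1$. They also settled the case of normal $T$ and proved that every invertible operator is a product of two commutators. The general case was left open. We prove that the above obstruction is the only one (Theorem~\ref{thm:comm}).

The second problem asks for the least number of positive factors needed for an invertible operator. {\sc Wu} \cite{Wu88} proved that seventeen suffice, and {\sc Phillips} \cite{Phi95} lowered this to seven. We show that the answer is five, and we characterize the operators for which four are enough (Theorem~\ref{thm:pos}). The same method gives the optimal numbers of self-adjoint and of involutive factors.

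\begin{table}[H]
\begin{center}
\begin{tabular}{l|c|c}
type of factors & best bound known to us & optimal number\\\hline
positive & $7$ \ \cite{Phi95} & $5$\\
self-adjoint & $6$ \ \cite{Wu88} & $4$\\
involutions & $7$ \ \cite{Rad81} & $5$
\end{tabular}
\end{center}
\caption{Numbers of factors needed for all invertible operators}
\end{table}

Our presentation resembles an idea of {\sc Gernandt}, {\sc Haller} and {\sc Reis} \cite{GHR21} from the theory of port-Hamiltonian differential-algebraic equations. They replace a matrix pencil $sE-A$ by the linear relation $\ran\left[\begin{smallmatrix}E\\A\end{smallmatrix}\right]$ and write it as a product of relations. They then derive a block triangular range representation of this product, in which the multi-valued part is split off. We describe Gaussian elimination in operator matrices in similar terms. For invertible operators which are not of the form \eqref{eq:thin}, the argument has three parts.

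\begin{center}\fbox{\begin{minipage}{11cm}
\begin{enumerate}[(i)]
\item A Schur complement exists as a linear relation for every pivot. For the pivot zero, it can be given an infinite-dimensional multi-valued part.
\item For a small invertible pivot, this part turns into a dominant diagonal block which we control. The Schur complement is then similar to a block companion matrix.
\item The pivots of a block companion matrix can be prescribed up to their product. In infinite dimensions, this product is no obstruction.
\end{enumerate}
\end{minipage}}\end{center}

As a result, such an operator is similar to a product of a lower and an upper block triangular matrix with identities on the diagonal (Theorem~\ref{thm:LU}). This is an operator counterpart of the matrix factorization theorem of {\sc Sourour} \cite{Sou86}. From \cite{GHR21} we take the terminology of linear relations, but no theorem. Operators of the form \eqref{eq:thin} are handled by perturbation theory.

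Section~\ref{sec:block} collects facts on pivots of block matrices, and Section~\ref{sec:rel} treats Schur complements as linear relations. The triangular factorization is proved in Section~\ref{sec:LU}. Section~\ref{sec:compact} deals with compact perturbations of the identity. The main results, together with examples on their sharpness, follow in Section~\ref{sec:main}. The proof of one normal form is deferred to the appendix.

\section{Preliminaries on block matrices}\label{sec:block}

Hilbert spaces are complex, separable and, except for $\C^d$ and where stated otherwise, infinite-dimensional. Operators are bounded. We write $S\sim T$ if $S$ and $T$ are similar; they may act on different spaces. An operator is {\em positive} if it is self-adjoint and nonnegative. It is an {\em involution} if its square is $I$. Following \cite{BP65}, an operator is of {\em class (F)} if it is not of the form \eqref{eq:thin}. A block matrix is {\em unit} lower (upper) triangular if it is lower (upper) triangular and its diagonal blocks are identities.

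\begin{definition}[Pivots]
Let $P_i$ be an invertible operator on $\Hc_i$, $i=1,\ldots,k$. An operator $T$ {\em has pivots} $(P_1,\ldots,P_k)$, if
\[T\sim L\diag(P_1,\ldots,P_k)\,U\]
for a unit lower triangular $L$ and a unit upper triangular $U$ on $\Hc_1\oplus\cdots\oplus\Hc_k$.
\end{definition}

We will use the following consequence of {\sc Rosenblum}'s theorem \cite{Ros56}: a block triangular matrix whose diagonal blocks have pairwise disjoint spectra is similar to its block diagonal.

\begin{lemma}\label{lem:piv}
Let $T$ be invertible. Then the following holds.
\begin{itemize}
\item[\rm (a)] If $T\sim\left[\begin{smallmatrix}P&B\\C&D\end{smallmatrix}\right]$ with invertible $P$, then $T$ has pivots $(P,D-CP^{-1}B)$.
\item[\rm (b)] If $T$ has pivots $(P_1,\ldots,P_k)$, then each $P_i$ may be replaced in this list by any list of pivots of $P_i$.
\item[\rm (c)] Let $T$ have pivots $(X_1Y_1,\ldots,X_kY_k)$ with invertible $X_i,Y_i$. Assume that the spectra of $X_1,\ldots,X_k$ are pairwise disjoint, and likewise those of $Y_1,\ldots,Y_k$. Then $T=XY$ with $X\sim\diag(X_1,\ldots,X_k)$ and $Y\sim\diag(Y_1,\ldots,Y_k)$.
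\end{itemize}
\end{lemma}
\begin{proof}
Statement (a) is one step of Gaussian elimination. For (b), note that block diagonal similarities preserve unit triangularity. We may therefore assume that $P_i=L'D'U'$ is itself in factored form. Then $L'$ and $U'$ can be absorbed into $L$ and $U$, which stay unit triangular in the refined decomposition. For (c), apply Rosenblum's theorem to $L\diag(X_1,\ldots,X_k)$ and to $\diag(Y_1,\ldots,Y_k)\,U$.
\end{proof}

The next lemma is where infinite dimensionality removes the determinant. Its proof combines the Whitehead identity with a standard cancellation argument for infinite direct sums, cf.\ \cite{HK58,BP66}. We use that, by the spectral theorem, every normal operator has a reducing subspace of infinite dimension and codimension.

\begin{lemma}\label{lem:16}
Every invertible operator is a product of $16$ operators with pivots $(I,I)$.
\end{lemma}
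\begin{proof}
For invertible $Z$ we have
\[
\begin{bmatrix}Z&0\\0&Z^{-1}\end{bmatrix}
=\left(\begin{bmatrix}I&0\\Z^{-1}-I&I\end{bmatrix}\begin{bmatrix}I&I\\0&I\end{bmatrix}\right)
\left(\begin{bmatrix}I&0\\Z-I&I\end{bmatrix}\begin{bmatrix}I&-Z^{-1}\\0&I\end{bmatrix}\right),
\]
so two factors suffice for $Z\oplus Z^{-1}$. For invertible $N$, the operator $N\oplus I$ is unitarily equivalent to
\[\diag(N,I,I,\ldots)=\diag(N,N^{-1},N,N^{-1},\ldots)\,\diag(I,N,N^{-1},N,\ldots).\]
Both operators on the right are unitarily equivalent to operators of the form $Z\oplus Z^{-1}$. Hence four factors suffice for $N\oplus I$. An invertible normal operator can be written as $N_1\oplus N_2=(N_1\oplus I)(I\oplus N_2)$, and thus as a product of eight factors. The polar decomposition now gives the claim.
\end{proof}

\begin{definition}[$m$-cyclic]
An operator $T$ on $\Hc$ is {\em $m$-cyclic}, if there is an operator $\Psi:\Gc\to\Hc$ such that
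\begin{equation}\label{eq:krylov}
[\Psi,T\Psi,\ldots,T^{m-1}\Psi]:\Gc^m\to\Hc
\end{equation}
is invertible.
\end{definition}

The set of $m$-cyclic operators is open. It is invariant under similarity and under multiplication by nonzero scalars. Further, for operators $Z_1,\ldots,Z_m$ on $\Gc$,
\begin{equation}\label{eq:vand}
\begin{gathered}
\diag(Z_1,\ldots,Z_m)\text{ is $m$-cyclic, if the $Z_i$ commute}\\
\text{and $Z_i-Z_j$ is invertible for all $i\neq j$.}
\end{gathered}
\end{equation}
Indeed, for $\Psi=[I,\ldots,I]^\top$, the operator \eqref{eq:krylov} is a Vandermonde matrix with commuting entries and invertible determinant.

\begin{proposition}\label{prop:cyc}
Let $T$ be invertible and $m$-cyclic with $m\geq2$. Then there is an invertible operator $\Delta$ such that $T$ has pivots $(P_1,\ldots,P_m)$ for every factorization $\Delta=P_1\cdots P_m$ into invertible operators.

In particular, if $m\geq16$, then $T$ has pivots $(I,\ldots,I)$ with $m+16$ entries.
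\end{proposition}
\begin{proof}
Let $\Phi:\Hc\to\Gc$ be the last block row of the inverse of \eqref{eq:krylov}. Then $\Phi T^j\Psi=0$ for $0\leq j\leq m-2$. Given invertible operators $P_1,\ldots,P_{m-1}$ on $\Gc$, set
\[\Psi_1\coloneqq\Psi,\qquad \Psi_{i+1}\coloneqq T\Psi_i-\Psi_iP_i,\quad i=1,\ldots,m-1.\]
The operator $\Sigma\coloneqq[\Psi_1,\ldots,\Psi_m]$ arises from \eqref{eq:krylov} by right multiplication with a unit upper triangular matrix. Hence $\Sigma$ is invertible, and the last block row of $\Sigma^{-1}$ is again $\Phi$.

Since $T\Psi_i=\Psi_iP_i+\Psi_{i+1}$, the leading $(m-1)\times(m-1)$ part of $\Sigma^{-1}T\Sigma$ is lower triangular with diagonal $P_1,\ldots,P_{m-1}$. Thus $T$ has pivots $(P_1,\ldots,P_{m-1},S)$, where $S$ is the Schur complement of this part. The operator $S^{-1}$ is the last diagonal block of $\Sigma^{-1}T^{-1}\Sigma$, that is, $S^{-1}=\Phi T^{-1}\Psi_m$. By the recursion,
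\[\Psi_m=(-1)^{m-1}\Psi P_1\cdots P_{m-1}+\sum_{j=1}^{m-1}T^j\Psi B_j\]
for some operators $B_j$. This gives
\[S^{-1}=(-1)^{m-1}\,\Phi T^{-1}\Psi\,P_1\cdots P_{m-1}.\]
Consequently, $\Phi T^{-1}\Psi$ is invertible. The operator $\Delta\coloneqq(-1)^{m-1}(\Phi T^{-1}\Psi)^{-1}$ does not depend on the $P_i$, and it fulfills $P_1\cdots P_{m-1}S=\Delta$. This proves the first statement.

For the second, factor $\Delta$ by Lemma~\ref{lem:16}, append $m-16$ identities, and apply Lemma~\ref{lem:piv}~(b).
\end{proof}

\section{Schur complements as linear relations}\label{sec:rel}

A {\em linear relation} from $\Hc_1$ to $\Hc_2$ is a subspace $\Sc\subseteq\Hc_1\oplus\Hc_2$. Its {\em multi-valued part} is $\mul\Sc\coloneqq\{y\,|\,(0,y)\in\Sc\}$. Graphs $\gr B$ of operators are linear relations. Inverses, products and operator-like sums of relations are formed in the same way as for graphs, see \cite[Sec.~3]{GHR21}.

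\begin{definition}[Schur relation]
Let $M=\left[\begin{smallmatrix}Q&B\\C&D\end{smallmatrix}\right]$, where $Q$ need not be invertible. The {\em Schur relation} of $M$ is
\[
\Sc(M)\coloneqq\gr D+(\gr C)(\gr Q)^{-1}\gr(-B)=\{(x,Cu+Dx)\,|\,Qu+Bx=0\}.
\]
\end{definition}

If $Q$ is invertible, then $\Sc(M)$ is the graph of $D-CQ^{-1}B$. In general, we have $\mul\Sc(M)=C\ker Q$.

We need a normal form with pivot zero, which is proved in the appendix. It refines constructions of {\sc Brown} and {\sc Pearcy} \cite{BP65} and of {\sc Anderson} and {\sc Stampfli} \cite{AS71}.

\begin{proposition}\label{prop:normal}
Every invertible operator $T$ of class {\rm (F)} is similar to an operator
\begin{equation}\label{eq:normal}
M_0=\begin{bmatrix}0&\Delta_0&0\\I&C_{11}&C_{12}\\0&C_{21}&C_{22}\end{bmatrix}\quad\text{on }\ell^2\oplus\ell^2\oplus\ell^2,
\end{equation}
where $\Delta_0$ is invertible and diagonal in the standard basis of $\ell^2$.
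\end{proposition}

From \eqref{eq:normal} we obtain a block lower triangular range representation of the Schur relation, for all pivots at once.

\begin{proposition}\label{prop:schur}
Let $T\sim M_0$ with $M_0$ as in \eqref{eq:normal}, and let $Q$ be any operator on $\ell^2$. Then $T$ is similar to a block matrix $M_Q$ with upper left block $Q$, such that
\begin{equation}\label{eq:range}
\Sc(M_Q)=\ran\begin{bmatrix}E_Q\\A_Q\end{bmatrix},\quad
E_Q=\begin{bmatrix}-\Delta_0^{-1}Q&0\\0&I\end{bmatrix},\quad
A_Q=\begin{bmatrix}I&0\\-C_{21}\Delta_0^{-1}Q&C_{22}\end{bmatrix}.
\end{equation}
In particular, $\mul\Sc(M_0)=\ell^2\oplus\{0\}$. If $Q$ is invertible, then $T$ has pivots $(Q,S_Q)$, where
\begin{equation}\label{eq:SQ}
S_Q=A_QE_Q^{-1}=\begin{bmatrix}-Q^{-1}\Delta_0&0\\C_{21}&C_{22}\end{bmatrix}.
\end{equation}
\end{proposition}
\begin{proof}
Set
\begin{align*}
M_Q&\coloneqq\begin{bmatrix}I&Q&0\\0&I&0\\0&0&I\end{bmatrix}M_0\begin{bmatrix}I&-Q&0\\0&I&0\\0&0&I\end{bmatrix}\\
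&=\begin{bmatrix}Q&\Delta_0+QC_{11}-Q^2&QC_{12}\\I&C_{11}-Q&C_{12}\\0&C_{21}&C_{22}\end{bmatrix}.
\end{align*}
With $y\coloneqq u+(C_{11}-Q)x+C_{12}z$, this operator maps $(u,x,z)$ to
\[(Qy+\Delta_0x,\;y,\;C_{21}x+C_{22}z).\]
We may use $y$ instead of $u$ as a free variable. The first component vanishes if, and only if, $x=-\Delta_0^{-1}Qy$. Parametrizing $\Sc(M_Q)$ by $(y,z)$ gives \eqref{eq:range}. The last statement follows from Lemma~\ref{lem:piv}~(a).
\end{proof}

\section{Triangular factorization via linear relations}\label{sec:LU}

We now move the pivot slightly away from zero. The multi-valued part of $\Sc(M_0)$ then becomes the block $-Q^{-1}\Delta_0$ in \eqref{eq:SQ}, which dominates the blocks $C_{21}$ and $C_{22}$ on which we have no information.

\begin{theorem}\label{thm:LU}
Let $T$ be invertible and of class {\rm (F)}. Then $T\sim LU$, where $L$ is a unit lower and $U$ is a unit upper triangular $65\times65$ block matrix.
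\end{theorem}
\begin{proof}
We use Propositions~\ref{prop:normal} and~\ref{prop:schur}. Split the standard basis of $\ell^2$ into $16$ infinite parts. Then $\Delta_0=\diag(\Delta_1,\ldots,\Delta_{16})$ with diagonal operators $\Delta_i$ on $\ell^2$. Fix $r>\|\Delta_0\|\,\|\Delta_0^{-1}\|$. For $\varepsilon>0$ let
\[Q\coloneqq\varepsilon\diag(rI,r^2I,\ldots,r^{16}I).\]
By \eqref{eq:vand}, $Q$ is $16$-cyclic. By \eqref{eq:SQ}, we have the norm convergence
\[\varepsilon S_Q\;\longrightarrow\;\diag(-r^{-1}\Delta_1,\ldots,-r^{-16}\Delta_{16},0)\qquad(\varepsilon\to0).\]
The $17$ diagonal blocks of the limit commute. Their differences are invertible, since every $\Delta_i$ is invertible and $r^{-i}\|\Delta_0^{-1}\|^{-1}>r^{-j}\|\Delta_0\|$ for $i<j$. Hence the limit is $17$-cyclic. As this property is open, $S_Q$ is $17$-cyclic for small $\varepsilon$.

Now $T$ has pivots $(Q,S_Q)$. By Proposition~\ref{prop:cyc}, the operators $Q$ and $S_Q$ have pivots $(I,\ldots,I)$ with $32$ and $33$ entries, respectively. Lemma~\ref{lem:piv}~(b) completes the proof.
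\end{proof}

Together with Lemma~\ref{lem:piv}~(c), this allows us to prescribe the similarity classes of two factors.

\begin{corollary}\label{cor:D}
Let $D=\diag(d_1I,\ldots,d_{65}I)$ with distinct nonzero $d_i\in\C$. Then every invertible operator of class {\rm (F)} can be written as $XY$ with $X\sim D$ and $Y\sim D^{-1}$.
\end{corollary}

We have not tried to minimize the number of blocks. The next example shows that two are not enough.

\begin{example}
Let $L$ and $U$ be unit lower and unit upper triangular $2\times2$ block matrices, and let $J=\diag(I,-I)$. Then $(LU)^{-1}=JULJ\sim LU$. Hence $\diag(I,2I)$, which is of class (F), does not have pivots $(I,I)$.
\end{example}

\section{Compact perturbations of the identity}\label{sec:compact}

For $T=I+K$ with compact $K$, the block $\Delta_0$ in \eqref{eq:normal} is not available. Instead, we multiply $T$ by an operator with absolutely continuous spectrum and show that the similarity class of the latter does not change.

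\begin{lemma}\label{lem:dec}
Let $K$ be compact on $\Hc$. Let $\Lambda$ be a countable set, $n_0\in\Lambda$, and $\varepsilon_n>0$ for $n\in\Lambda\setminus\{n_0\}$. Then $\Hc$ is an orthogonal sum of infinite-dimensional subspaces $\Hc_n$, $n\in\Lambda$, whose projections $\Pi_n$ fulfill
\[\|K\Pi_n\|+\|\Pi_nK\|\leq\varepsilon_n\qquad\text{for all }n\neq n_0.\]
\end{lemma}
\begin{proof}
For an orthonormal basis $(e_j)$, the numbers $\|Ke_j\|+\|K^*e_j\|$ tend to zero. Hence there are disjoint infinite index sets, one for each $n\neq n_0$, over which these numbers sum to at most $\varepsilon_n$. We can choose them so that infinitely many indices remain, and assign those to $n_0$.
\end{proof}

By a {\em bilateral shift} we mean an operator unitarily equivalent to $(x_n)\mapsto(x_{n-1})$ on $\ell^2(\Z;\Gc)$. If $W$ is a bilateral shift, then so is $\lambda W^{-1}$ for $|\lambda|=1$. The following proof uses the method of {\sc Friedrichs} \cite{Fri65}, which was applied to shifts by {\sc Freeman} \cite{Fre65}.

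\begin{proposition}\label{prop:shift}
Let $T=I+K$ be invertible with $K$ compact. Then there is a bilateral shift $W$ with $WT\sim W$.
\end{proposition}
\begin{proof}
{\em Step 1:} We remove the large part of $K$. Apply Lemma~\ref{lem:dec} with $\Lambda=\Z$, $n_0=0$ and $\varepsilon_n=\varepsilon4^{-|n|}$. Identify $\Hc$ with $\ell^2(\Z;\Gc)$, and let $W$ be the shift on this space. For a block matrix $B=(B_{mn})$ set
\[|B|_1\coloneqq\sum_{m,n}\|B_{mn}\|,\qquad |B|_w\coloneqq\sum_{d}\sup_n\|B_{n+d,n}\|.\]
Both expressions are at least $\|B\|$. The operator $R\coloneqq K-\Pi_0K\Pi_0$ fulfills $\|R_{mn}\|\leq\varepsilon2^{-|m|-|n|}$, and thus $|R|_1\leq9\varepsilon$.

For small $\varepsilon$, the operator $T_0\coloneqq T-R$ is invertible with
\[\|T_0^{\pm1}\|\leq\mu\coloneqq2\max\{\|T\|,\|T^{-1}\|\}.\]
It is block diagonal, and its only diagonal block other than $I$ is $T_{00}$. Let $S$ be block diagonal with blocks $I$ for $n\leq0$ and $T_{00}$ for $n\geq1$. Then $WT_0=SWS^{-1}$, whence
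\[S^{-1}WTS=W(I+R'),\qquad R'\coloneqq(W^{-1}S^{-1}W)RS.\]
The operator $W^{-1}S^{-1}W$ is block diagonal, so $|R'|_1\leq9\mu^2\varepsilon$. We fix $\varepsilon$ such that $|R'|_1<\frac12$.

{\em Step 2:} We show that $W(I+R')\sim W$. For $|B|_1<\infty$ define $\Gamma(B)$ by $\Gamma(B)_{mn}\coloneqq\sum_{k\geq1}B_{m-k,n-k}$. Then
\[|\Gamma(B)|_w\leq|B|_1,\qquad W^{-1}\Gamma(B)W-\Gamma(B)=B.\]
Moreover, $|R'X|_1\leq|R'|_1|X|_w$. Therefore, $X\mapsto I+\Gamma(R'X)$ is a contraction of the Banach space of all $X$ with $|X|_w<\infty$. Its fixed point satisfies
\[|X-I|_w\leq\frac{|R'|_1}{1-|R'|_1}<1,\]
so $X$ is invertible. Finally, $W^{-1}XW=X+R'X$ means that $XW=W(I+R')X$.
\end{proof}

For positive factors we need two published results.
\begin{itemize}
\item[(K)] ({\sc Kato} \cite[Thms.~1.5 and~5.1]{Kat66}) Let $N$ be self-adjoint. Let $A,B$ be operators such that $A(N-z)^{-1}A^*$ and $B(N-z)^{-1}B^*$ are uniformly bounded for $z\notin\R$, and $\sup_{z\notin\R}\|A(N-z)^{-1}B^*\|<1$. Then $N+B^*A\sim N$.
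\item[(S)] ({\sc Sourour} \cite[Thm.~1]{Sou86}) Let $F$ be an invertible nonscalar $p\times p$ matrix, and let $\zeta^p=\det F$. Then $F\sim\zeta LU$ for a unit lower triangular matrix $L$ and a unit upper triangular matrix $U$.
\end{itemize}

\begin{lemma}\label{lem:small}
Let $K$ be compact with $\|K\|\leq c\coloneqq1/200$. Then $I+K$ is a product of two operators which are similar to invertible positive operators.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:dec} with $\Lambda=\{1,2,\ldots\}$, $n_0=1$ and $\varepsilon_n=c\,16^{1-n}$, and identify $\Hc$ with $\ell^2(\Lambda;\Gc)$. Then $\|K_{mn}\|\leq16c\,4^{-m-n}$ for all $m,n$. With $A\coloneqq\diag(2^{-n}I)_{n\geq1}$, this gives $K=AK'A$ with $\|K'\|\leq16c$.

Define $N$ by $(Nx)_n\coloneqq x_{n-1}+3x_n+x_{n+1}$, where $x_0\coloneqq0$. Then $I\leq N\leq5I$ and $NA=AN'$ with $\|N'\|\leq6$. Hence $NK=ACA$ with $\|C\|\leq96c$.

Every $z\notin\R$ can be written as $z=3+\xi+\xi^{-1}$ with $|\xi|<1$. The resolvent $(N-z)^{-1}$ has the scalar entries
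\[-\xi^{|m-n|+1}\big(1+\xi^2+\cdots+\xi^{2\min\{m,n\}-2}\big),\]
whose modulus is at most $m$. Therefore,
\[\|A(N-z)^{-1}A\|\leq\sum_{m,n\geq1}m\,2^{-m-n}=2.\]
Since $192c<1$, we can apply (K) with $B^*=AC$ and obtain $N(I+K)\sim N$. Now write $I+K=N^{-1}\cdot N(I+K)$.
\end{proof}

\begin{proposition}\label{prop:compactpos}
Let $T=I+K$ be invertible with $K$ compact. Then $T$ is a product of two operators which are similar to invertible positive operators.
\end{proposition}
\begin{proof}
{\em Step 1:} We show that $T$ has pivots of the form $I+K_i$ with $K_i$ compact and $\|K_i\|\leq c$. Splitting off the eigenvalues of $K$ of modulus at least $c/4$ gives $T\sim F\oplus(I+K')$. Here $F$ acts on some $\C^d$ and does not have the eigenvalue one, and the compact operator $K'$ has spectral radius less than $c/4$. Passing to the equivalent Hilbert norm $(\sum_{n\geq0}(4/c)^{2n}\|K'^nx\|^2)^{1/2}$, we may assume that $\|K'\|\leq c/4$. If $d=0$, we are done.

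Otherwise, choose $p>d$ so large that $\det F$ has a $p$-th root $\zeta$ with $|\zeta-1|<c/2$. The matrix $F\oplus I_{p-d}$ is nonscalar, so (S) applies to it. Adding a copy of $\ell^2$ to each of the $p$ coordinates, we find an invertible operator $S$ with
\[S^{-1}(F\oplus I_{\ell^2})S=L\diag(\zeta\oplus I,\ldots,\zeta\oplus I)\,U\eqqcolon M,\]
where $L$ and $U$ are unit lower and unit upper triangular. We fix $S$ and $M$.

Let $\eta>0$. By Lemma~\ref{lem:dec}, there is a subspace of infinite dimension and codimension whose projection $\Pi$ fulfills $\|K'\Pi\|+\|\Pi K'\|\leq\eta$. We identify it unitarily with $\ell^2$ and conjugate by $S\oplus I$. This gives
\[T\sim\begin{bmatrix}M+O(\eta)&O(\eta)\\O(\eta)&T_2\end{bmatrix},\qquad\|T_2-I\|\leq c/4,\]
with constants independent of $\eta$. For small $\eta$, Gaussian elimination in this $(p+1)\times(p+1)$ block matrix is possible. The resulting pivots differ by $O(\eta)$ from $\zeta\oplus I,\ldots,\zeta\oplus I,T_2$, so they are within distance $c$ of $I$. They equal $I$ modulo compact operators, because the block matrix does.

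{\em Step 2:} By Lemma~\ref{lem:small}, the $i$-th pivot equals $X_iY_i$, where both factors are similar to invertible positive operators. For large $t>0$, the spectra of the operators $t^iX_i$ are pairwise disjoint, and so are those of the operators $t^{-i}Y_i$. The claim follows from Lemma~\ref{lem:piv}~(c).
\end{proof}

\section{Commutators and products of positive operators}\label{sec:main}

We denote the spectral radius by $\rho$. In the proofs of this section, $x,y,w$ denote elements of the Calkin algebra. We start with the solution of the problem of {\sc Brown} and {\sc Pearcy}.

\begin{theorem}\label{thm:comm}
For an invertible operator $T$, the following statements are equivalent.
\begin{itemize}
\item[\rm (a)] $T$ is a multiplicative commutator.
\item[\rm (b)] $T$ is a product of two operators which are similar to unitary operators.
\item[\rm (c)] $T$ is a product of four involutions.
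\item[\rm (d)] $T$ is not of the form $\lambda I+K$ with $K$ compact and $|\lambda|\neq1$.
\end{itemize}
\end{theorem}
\begin{proof}
``(d)$\Rightarrow$(a),(b),(c)'': We claim that
\begin{equation}\label{eq:XY}
T=XY\quad\text{with}\quad X\sim Y\sim W,
\end{equation}
where $W$ is the shift on $\ell^2(\Z;\Gc)$ or the cyclic shift on $\ell^2(\Z/65\Z;\Gc)$.

If $T$ is of class (F), apply Corollary~\ref{cor:D} with the $65$-th roots of unity. Then $D$ and $D^{-1}$ are unitarily equivalent to the cyclic shift. Otherwise, $T=\lambda(I+K)$ with $|\lambda|=1$ and compact $K$. With $W$ from Proposition~\ref{prop:shift}, we take $X=\lambda W^{-1}$ and $Y=W(I+K)$. This proves \eqref{eq:XY}, and hence (b).

In both cases, $W$ is the product of the two self-adjoint involutions induced by the reflections $n\mapsto-n$ and $n\mapsto1-n$. This gives (c). It also gives $W\sim W^{-1}$. Thus $Y=SX^{-1}S^{-1}$ for some invertible $S$, which is (a).

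``(a), (b) or (c) $\Rightarrow$(d)'': Let $T=\lambda I+K$ with $K$ compact. In case (a), we have $x=\lambda\,wxw^{-1}$ for invertible $x,w$, and thus $\rho(x)=|\lambda|\rho(x)$. In cases (b) and (c), we have $xy=\lambda$ with $\rho(x)=\rho(x^{-1})$ and $\rho(y)=\rho(y^{-1})$; for (c), note that a product of two involutions is similar to its inverse. Then $x=\lambda y^{-1}$ and $x^{-1}=\lambda^{-1}y$ give $|\lambda|\rho(y)=|\lambda|^{-1}\rho(y)$. In each case, $|\lambda|=1$.
\end{proof}

For invertible $S$, we will use the identity
\begin{equation}\label{eq:sim}
S(AB)S^{-1}=(SAS^*)\big((S^*)^{-1}BS^{-1}\big).
\end{equation}
It shows that being a product of two self-adjoint operators, or of two positive operators, is invariant under similarity. Note also that, if a product of self-adjoint operators is invertible, then so is every factor. Indeed, the first factor is surjective and hence invertible, and we can proceed inductively.

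\begin{theorem}\label{thm:pos}
The following holds.
\begin{itemize}
\item[\rm (a)] An invertible operator is a product of four positive operators if, and only if, it is not of the form $\lambda I+K$ with $K$ compact and $\lambda\notin(0,\infty)$.
\item[\rm (b)] Every operator $T$ with $\dim\ker T=\dim\ker T^*$ is a product of five positive operators. In particular, this holds for every invertible operator.
\end{itemize}
\end{theorem}
\begin{proof}
(a) By \eqref{eq:sim}, an operator similar to a positive one is a product of two positive operators. Sufficiency therefore follows from Corollary~\ref{cor:D} with $d_i=i$ for operators of class (F), and from Proposition~\ref{prop:compactpos} for $\lambda I+K$ with $\lambda>0$.

Conversely, a product $AB$ of invertible positive operators is similar to $A^{1/2}BA^{1/2}$. Hence, if $\lambda I+K$ is an invertible product of four positive operators, then $x=\lambda y^{-1}$ for some $x,y$ with spectra in $(0,\infty)$. This forces $\lambda>0$.

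(b) We have $T=V|T|$ with unitary $V$. If $V$ is of class (F), we apply (a) to $V$. Otherwise, let $\Pi$ be the projection onto a reducing subspace of $|T|$ of infinite dimension and codimension. Then $V(I+\Pi)^{-1}$ is invertible and of class (F), and $(I+\Pi)|T|$ is positive. Their product is $T$, so (a) applies again.
\end{proof}

\begin{corollary}\label{cor:sa}
Every invertible operator is a product of four self-adjoint operators, and also a product of five involutions.
\end{corollary}
\begin{proof}
For operators of class (F), this is contained in Theorems~\ref{thm:comm} and~\ref{thm:pos}. Let $T=\lambda I+K$ be invertible with $K$ compact, so that $\lambda\neq0$. Then $|\lambda|^{-1}T$ has a factorization \eqref{eq:XY}. By \eqref{eq:sim}, both of its factors are products of two self-adjoint operators. Further, let $J=\diag(I,-I)$. Then $JT$ is of class (F), and hence a product of four involutions. Now use $T=J(JT)$.
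\end{proof}

The following known examples show that none of these numbers can be lowered.

\begin{example}
By Theorem~\ref{thm:pos}, the operator $-I$ is not a product of four positive operators. By Theorem~\ref{thm:comm}, $2I$ is not a product of four involutions.

Finally, $e^{i\pi/4}I$ is not a product $ABC$ of three self-adjoint operators, cf.\ \cite{Rad69}. Otherwise, the spectrum of $AB=e^{i\pi/4}C^{-1}$ would lie in $e^{i\pi/4}\R\setminus\{0\}$. But $AB\sim BA=(AB)^*$, so this spectrum is symmetric with respect to the real axis, which is impossible.
\end{example}

{\sc Wu} \cite{Wu88} showed that $T$ is a finite product of positive operators if, and only if, $\dim\ker T=\dim\ker T^*$ or $\ran T$ is not closed. The first case is covered by Theorem~\ref{thm:pos}. In the second, we need at most one more factor. The subspace $\Nc$ below is obtained by a standard construction for operator ranges, cf.\ \cite{FW71}.

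\begin{corollary}\label{cor:six}
Every operator with non-closed range is a product of six positive operators.
\end{corollary}
\begin{proof}
By Theorem~\ref{thm:pos}~(b), and by passing to the adjoint if necessary, we may assume that $\dim\ker T<\dim\ker T^*$. Let $d\in\{1,2,\ldots,\infty\}$ be the difference, and let $T=VP$ be the polar decomposition.

Infinitely many of the spectral subspaces of $P$ for the intervals $(2^{-j-1},2^{-j}]$, $j\geq0$, are nonzero. Group them into $d$ disjoint infinite families. The closed span of each family reduces $P$ and contains a vector outside $\ran P$. These $d$ vectors span a closed subspace $\Nc\perp\ker P$ with $\dim\Nc=d$ and $\Nc\cap\ran P=\{0\}$.

Define $B:\Hc\to\Hc\oplus\Nc$ by $Bx\coloneqq(Px,\Pi_\Nc x)$. Then $\ker B=\ker P$ and $\ker B^*=\ker P\oplus\{0\}$. Hence $B=V_1|B|$ with unitary $V_1:\Hc\to\Hc\oplus\Nc$. We obtain $T=A|B|$ for the partial isometry $A\coloneqq[V,0]V_1$, and
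\[\dim\ker A=\dim\ker T+d=\dim\ker A^*.\]
Thus $A=\Pi V_2$ with an orthogonal projection $\Pi$ and a unitary $V_2$. Now apply Theorem~\ref{thm:pos}~(b) to $V_2|B|$.
\end{proof}

We close with a comparison to earlier work.

\begin{remark}\
\begin{itemize}
\item[(i)] The implication ``(a)$\Rightarrow$(d)'' of Theorem~\ref{thm:comm} is due to \cite{BP66}, as is its converse for normal operators. To our knowledge, the converse for general operators is new.
\item[(ii)] For normal operators, four self-adjoint factors were obtained by {\sc Radjavi} \cite{Rad69}. Approximation in norm by products of positive operators was studied in \cite{KLMR93}, whereas our factorizations are exact. Products of two positive operators are treated in \cite{CDMM21}.
\item[(iii)] We do not know whether five factors always suffice in Corollary~\ref{cor:six}.
\end{itemize}
\end{remark}

\section{Appendix}

\begin{proof}[Proof of Proposition~\ref{prop:normal}]\

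{\em Step 1:} We show that there is $\gamma>0$ such that every closed subspace of finite codimension contains a unit vector $e$ with
\begin{equation}\label{eq:gamma}
\|Te-\langle Te,e\rangle e\|\geq\gamma.
\end{equation}
This is known from \cite{BP65}; we include the argument. Assume that, for some $\gamma>0$, \eqref{eq:gamma} fails for all unit vectors in a closed subspace $\Nc$ of finite codimension. For orthonormal $e,f\in\Nc$ we then have $|\langle Te,f\rangle|<\gamma$. Applying this also to the pair $(e\pm f)/\sqrt2$ gives $|\langle Te,e\rangle-\langle Tf,f\rangle|<4\gamma$.

Fix $e$ and set $\lambda\coloneqq\langle Te,e\rangle$. Then $\|Tf-\lambda f\|<5\gamma$ for all unit vectors $f\in\Nc$ with $f\perp e$. Hence $T$ has distance at most $5\gamma$ from the closed set of operators of the form \eqref{eq:thin}. Since $T$ is of class (F), this is impossible for small $\gamma$.

{\em Step 2:} We construct operators $V:\ell^2\to\Hc$ and $\Phi:\Hc\to\ell^2$ with
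\begin{equation}\label{eq:VPhi}
\Phi V=I,\qquad\Phi TV=0,\qquad\Phi T^2V=\Delta_0,
\end{equation}
where $\Delta_0$ is diagonal and invertible, and $\ker\Phi\cap\ker\Phi T$ is infinite-dimensional.

By Step~1, we can inductively choose unit vectors $e_1,e_2,\ldots$ satisfying \eqref{eq:gamma}, such that the spaces $\mathcal F_n\coloneqq\Span\{e_n,Te_n,T^2e_n\}$ are mutually orthogonal. Indeed, this imposes only finitely many linear conditions on each $e_n$. Let $u_n,w_n\in\mathcal F_n$ be the orthogonal projections of $e_n$ and $T^2e_n$ onto $(Te_n)^\perp$. By \eqref{eq:gamma},
\begin{align*}
\|u_n\|&=\dist(e_n,\C Te_n)=\frac{\dist(Te_n,\C e_n)}{\|Te_n\|}\geq\frac{\gamma}{\|T\|},\\
\|w_n\|&=\dist(T^2e_n,\C Te_n)\geq\frac{\dist(Te_n,\C e_n)}{\|T^{-1}\|}\geq\frac{\gamma}{\|T^{-1}\|}.
\end{align*}
Choose $\theta_n\in\C$ with $|\theta_n|=1$ and $\langle u_n,\theta_nw_n\rangle\geq0$, and set
\[f_n\coloneqq\frac{u_n}{\|u_n\|}+\theta_n\frac{w_n}{\|w_n\|}\in\mathcal F_n.\]
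Then $\|f_n\|\leq2$ and
\[\langle e_n,f_n\rangle\geq\|u_n\|,\qquad\langle Te_n,f_n\rangle=0,\qquad|\langle T^2e_n,f_n\rangle|\geq\|w_n\|.\]
We use only the even indices and define
\[V(a_n)_{n\geq1}\coloneqq\sum_{n\geq1}a_ne_{2n},\qquad\Phi x\coloneqq\left(\frac{\langle x,f_{2n}\rangle}{\langle e_{2n},f_{2n}\rangle}\right)_{n\geq1}.\]
By the above bounds and the orthogonality of the spaces $\mathcal F_n$, both operators are bounded and \eqref{eq:VPhi} holds. The diagonal entries of $\Delta_0$ are bounded away from zero. All $e_n$ with odd $n$ lie in $\Nc\coloneqq\ker\Phi\cap\ker\Phi T$, so this space is infinite-dimensional.

{\em Step 3:} We derive \eqref{eq:normal}. By \eqref{eq:VPhi}, the operator
\[\begin{bmatrix}\Phi\\\Phi T\end{bmatrix}[V,TV]=\begin{bmatrix}I&0\\0&\Delta_0\end{bmatrix}\]
is invertible. Hence, with a unitary operator $\iota:\ell^2\to\Nc$, the operator
\[\Sigma\coloneqq[V,TV,\iota]:\ell^2\oplus\ell^2\oplus\ell^2\to\Hc\]
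is invertible. Since $\Phi\Sigma=[I,0,0]$, the first block row of $\Sigma^{-1}$ is $\Phi$. Therefore, the first block row of $\Sigma^{-1}T\Sigma$ is $\Phi T\Sigma=[0,\Delta_0,0]$. Its first block column is $\Sigma^{-1}TV=[0,I,0]^\top$. This is the form \eqref{eq:normal}.
\end{proof}

\end{document}
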